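# Finding Points on Elliptic Curves in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over a fixed number field. A descent of fixed degree leaves a search for points that is exponential in their height. We show that a $2^k$-descent can be performed, on each Selmer element, in time polynomial in $2^k$. Given the factorisation of the discriminant of $E$, we then list all points of logarithmic height at most $h$ in expected time polynomial in $h$, the length of the equation, the order of a $2^k$-Selmer group, and the discriminant of the field of a point of order 2. No unproved hypothesis is used. Then we compute Mordell–Weil groups. For curves of bounded rank with a rational point of order 2, the time is polynomial in the lengths of the input and output and in the order of $\mathrm{Sha}[2^\infty]$, whenever this group is finite.

## 1 Introduction

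Let $E$ be an elliptic curve over a number field $K$. Generators of $E(K)$ can be enormous, and a direct search for the points of logarithmic height at most $h$ takes time exponential in $h$. An $n$-descent replaces $E$ by finitely many genus one curves on which the same points have smaller height. Equations for these curves are constructed in [CFOSS]. For $n\le4$ they are minimised and reduced in [CFS], and their minimal models are counted in [Sa]. The purpose of this theory is to find points, and in this paper we ask how fast that can be done.

We fix $K$, and all implied constants may depend on it. Write
$$E:\ y^2=x^3+Ax+B,\qquad A,B\in\mathcal O_K,$$
with discriminant $\Delta$. Let $H$ be the maximum of $3$ and the absolute values of the conjugates of $A^3$ and $B^2$. Then $\ell=\log H$ measures the length of the equation. Let $\operatorname{ht}(P)$ be the absolute logarithmic height of $x(P)$. The canonical height satisfies $\hat h=\operatorname{ht}+O(\ell)$.

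Fix a point $T_0$ of order 2, rational if possible, and let $D=|\operatorname{disc}K(T_0)|$. Thus $D\le H^{O(1)}$, and $D$ is constant if $T_0$ is rational.

The input of our algorithms consists of $A$, $B$ and the prime factors of the norm of $\Delta$. The algorithms make random choices, but their output is always correct. Time means expected time. Our main results are the following.

* Let $n\ge 2$ be the least power of 2 with $n^2\ge h+\ell$. The points with $\operatorname{ht}(P)\le h$ can be listed in time polynomial in $h$, $\ell$, $D$ and $\#\mathrm{Sel}_n(E/K)$ (Theorem 4.3).
* If $\mathrm{Sha}(E/K)[2^\infty]$ is finite and the rank is bounded, then $E(K)$ can be computed in time polynomial in $\ell$, $D$, $\#\mathrm{Sha}[2^\infty]$ and the heights of generators (Theorem 6.1).
* Over $\mathbb Q$, the Birch and Swinnerton-Dyer conjecture implies that a Mordell–Weil group of rank $r$ can be computed in time $(r!\,H)^{O(1)}$ (Corollary 6.2).

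Explicit descents have been developed in several further degrees, including 6, 8, 9 and 12, see [F1], [St], [Cr]. In each fixed degree the remaining search is exponential in $h$. Letting the degree grow leads to class groups of large fields and to the splitting of large matrix algebras, and the algorithm of [IRS] for the latter is exponential in the degree. Heegner points [E1] apply in analytic rank one, at a cost that grows like a power of the conductor. Manin's conditional algorithm [Man] is exponential in a power of $H$. We know of no published algorithm that is polynomial in $h$ for curves of arbitrary rank.

The fields arising in a $2^k$-descent are towers of quadratic extensions. Kutas [Ku] reduced conics over a quadratic field to quadratic forms over the base field, using a factoring oracle, and Fisher [F2] made a related reduction in the course of higher descents. Both reflect the exact sequence of Witt groups of a quadratic extension ([Lam], Chapter VII). We give an integral form of this reduction which factors nothing and can be iterated. The resulting computation of $S$-units modulo squares extends that of quadratic 2-class groups in [Lag] and [BS]. At the bottom of the tower we use the completion method of Simon [Si] and Castel [Ca]. The final search is the lattice method of Coppersmith [Co], Elkies [E2] and Heath-Brown [HB].

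In §2 we collect algorithms for quadratic lattices, and in §3 we apply them to towers. In §4 we perform the descent and state the main theorem, which is proved in §5. Mordell–Weil groups are treated in §6.

We have not optimised the exponents and make no claim of practicality. For curves without a rational point of order 2, we have not been able to replace $D$ by $\log D$.

## 2 Quadratic lattices

We use the standard polynomial time algorithms for ideals, lattices, LLL reduction, factoring polynomials, Galois groups of normal fields, and the decomposition of a given rational prime [Len]. Rings of integers can be computed in polynomial time when the ramified primes are known [BL]. So can square classes and Hilbert symbols at a given prime [Vo].

Sometimes we need an element satisfying a condition modulo every prime dividing an unfactored ideal, and we have candidates of which at least one works at each prime. Taking gcds splits the ideal according to which candidates work, and the Chinese remainder theorem combines them. We call this *patching*.

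Let $F$ be a number field of degree $d$ containing $i=\sqrt{-1}$, with ring of integers $\mathcal O$ and absolute discriminant $D_F$. Let $S$ be a given finite set of rational primes containing 2, with product $N_S$. Set $R=\mathcal O[1/N_S]$. Ideals and lattices are over $R$ unless we say otherwise.

Let $(V,b)$ be a quadratic space of dimension $m$ over $F$, and put $q(x)=b(x,x)$. Every such space with $m\ge5$ is isotropic. The Witt ring of $F$ satisfies $2=0$ and $I^3=0$.

A *Lagrangian* is a totally isotropic subspace of dimension $m/2$. If $U$ is totally isotropic, then self-dual lattices and Lagrangians of $V$ induce the same in $U^\perp/U$, and Lagrangians of $U^\perp/U$ pull back to $V$. An integral lattice $\Lambda$ has a *discriminant module* $\Lambda^\vee/\Lambda$, with an $F/R$-valued form. Enlarging $\Lambda$ by a totally isotropic submodule is called *gluing*.

We call an object *small* if its coordinates on a reduced basis of $\mathcal O$ have logarithmic height at most $(dm)^{O(1)}\log(N_SD_F)$. For ideals and elements we take $m=1$.

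**Lemma 2.1.** *The following can be done in polynomial time.*

(i) *Given a self-dual lattice in $V$, find a totally isotropic $U$ and a basis of $U^\perp/U$ in which the induced lattice is small and the Gram matrix is small and integral.*

(ii) *Given a Lagrangian for a small integral Gram matrix, find a small Lagrangian.*

(iii) *Find a small integral ideal in a given ideal class. Given $\mathfrak b=\gamma\mathfrak c^2$ with $\mathfrak b$ small and integral, find such an expression with $\gamma$ and $\mathfrak c$ small.*

**Proof.** (i) Diagonalise $q=\sum a_jx_j^2$. Let $L$ be the $\mathcal O$-lattice that agrees with the given lattice outside $S$ and is diagonal above $S$, with coefficients of valuation 0 or 1. Then $L\subset L^\vee\subset N_S^{-1}L$. Put
$$\|x\|^2=\sum_{\tau:F\to\mathbb C}\sum_j|\tau a_j|\,|\tau x_j|^2 .$$
Then $|\tau b(x,y)|\le\|x\|\|y\|$, and $\operatorname{Tr}_{F/\mathbb Q}b$ identifies $V\otimes\mathbb R$ isometrically with its dual. The lattice dual to $L$ under this pairing lies in $(N_SD_F)^{-1}L$.

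Take an LLL-reduced $\mathbb Z$-basis $(v_j)$ of $L$. Let $t$ be the last index whose Gram–Schmidt length is at most $C=dmN_SD_F$. Then $v_1,\dots,v_t$ have length at most $2^{dm}C$. Their annihilator in the dual lattice has Gram–Schmidt lengths less than $1/C$. It is therefore spanned over $\mathbb Q$ by vectors of $L$ of length less than 1. The form $b$ vanishes on these vectors, since its values are algebraic integers with all conjugates of absolute value less than 1.

Hence $U=\{v_1,\dots,v_t\}^\perp$ is totally isotropic, and some of $v_1,\dots,v_t$ form a basis of $U^\perp/U$. Their Gram matrix $G$ is small. The induced lattice lies between $R^{m'}$ and $G^{-1}R^{m'}$, where $m'=\dim U^\perp/U$, so it is small too.

(ii) We follow the descent of Cassels, in its form for subspaces [Va]. Let $G$ be the Gram matrix and $L=\mathcal O^m$. Let $U$ be the Lagrangian, with Plücker vector $\omega$ and multiplicative height $H(U)$ relative to $F$. The lattice $L/(L\cap U)$ has covolume $D_F^{m/4}/H(U)$, up to normalisation. So LLL finds a nonzero $\bar w$ in it with
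$$\|\bar w\|\le 2^{O(dm)}D_F\,H(U)^{-2/dm}.$$
Choose a lift $w\in L$ with $q(w)\ne0$. The reflection in $w$ takes $U$ to a Lagrangian $U'$ with Plücker vector
$$\omega'=q(w)\omega-2w\wedge\iota_w\omega ,$$
where $\iota_w$ is contraction with $b(w,\cdot)$.

This expression is unchanged on adding a vector of $U$ to $w$. At each infinite place we may therefore replace $w$ by its projection orthogonal to $U$. At finite places $\omega'$ is no larger than $\omega$. Thus
$$H(U')\le H(U)\,(3\|G\|\,\|\bar w\|^2)^d .$$
The height is halved at each step until $U$ is small.

(iii) The first assertion is the usual LLL reduction of ideals. For the second, choose an $\mathcal O$-ideal $\mathfrak c_0$ generating $\mathfrak c$ such that $\gamma\mathfrak c_0^2$ has valuations 0 or 1 above $S$. Find $x\in\mathfrak c_0$ that is short for $\sum_\tau|\tau\gamma||\tau x|^2$, and use $(\gamma x^2,x^{-1}\mathfrak c)$. ∎

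An integral ideal $\mathfrak g$ is *cyclic* if $R/\mathfrak g\cong\mathbb Z/M$ for some $M$, which is necessarily odd.

**Lemma 2.2.** *Let $\mathfrak m$ be an integral ideal, and let $\alpha_j^0$ generate $\mathfrak a_j/\mathfrak a_j\mathfrak m$ for $1\le j\le w$. In polynomial time we can find $\alpha_j\equiv\alpha_j^0 \bmod \mathfrak a_j\mathfrak m$ such that the ideals $\mathfrak g_j=\alpha_j\mathfrak a_j^{-1}$ are pairwise coprime and prime to $\mathfrak m$, and have cyclic product.*

**Proof.** We may work with $\mathcal O$-ideals. After adjusting the $\alpha_j^0$, we may assume that they are nonzero and that $(dw)!$ divides $\mathfrak m$. Choose $\mu_j\in\mathfrak a_j\mathfrak m$ with $(\alpha_j^0,\mu_j)=\mathfrak a_j$. Adding small multiples of $\alpha_j^0\omega$ to $\mu_j$, for a primitive element $\omega\in\mathfrak m$, we arrange that the $\theta_j=\alpha_j^0/\mu_j$ are pairwise non-conjugate primitive elements of $F$. Then
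$$g(t)=\prod_j \operatorname{N}(\alpha_j^0+t\mu_j)/\operatorname{N}\mathfrak a_j\in\mathbb Z[t]$$
is primitive and separable of degree $dw$. Let $Z$ be its discriminant times its leading coefficient.

A prime $p\le dw$ divides no value of $g$. A larger prime fails to divide one of $g(0),\dots,g(dw)$. By patching we find $t$ with $g(t)$ prime to $Z$, and we put $\alpha_j=\alpha_j^0+t\mu_j$. A prime $p\mid g(t)$ then divides the norm of just one $\mathfrak g_j$. The $p$-part of $\mathcal O/\mathfrak g_j$ is $\mathbb Z_p[\theta_j]/(\theta_j+t)$, which is cyclic. ∎

Cyclic ideals are useful because of the following unconditional result.

**Theorem 2.3** (Adleman, Estes and McCurley [AEM]). *Given an odd integer $M$ and units $u,v$ modulo $M$, a solution of $x^2+uy^2\equiv v \pmod M$ can be found in expected polynomial time, without the factorisation of $M$.*

**Lemma 2.4.** *Let $V$ be hyperbolic, with a lattice satisfying $\Lambda^\vee=\mathfrak m^{-1}\Lambda$ for some ideal $\mathfrak m$. In polynomial time we can find a scalar multiple of $b$ together with a self-dual lattice for it.*

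**Proof.** By Lemma 2.2 we may scale $b$ so that $\mathfrak m$ is cyclic. Let $g$ generate $\mathfrak m/\mathfrak m^2$. Then $b/g$ is a unimodular form on $\Lambda/\mathfrak m\Lambda\cong(\mathbb Z/M)^m$, and we diagonalise it by patching. Theorem 2.3 transforms $\langle u,u'\rangle$ into $\langle1,uu'\rangle$, so we reach $\langle1,\dots,1,u\rangle$.

The determinant of $V$ is a square in $F$, so we know a square root of $u$. We also know one of $-1$. This gives a free Lagrangian modulo $\mathfrak m$. If $\Lambda_1\subset\Lambda$ is its preimage, then $\mathfrak m^{-1}\Lambda_1$ is self-dual. ∎

**Lemma 2.5.** *For each $\nu$ there is an $m_\nu$ such that, if $d\le\nu$, a nonzero isotropic vector of any form in $m_\nu$ variables over $F$ can be found in polynomial time.*

**Proof.** We first treat 36 variables over $\mathbb Q(i)$, with $S=\{2\}$. Assume that the form is nondegenerate, diagonal and integral. Express its coefficients over a coprime base and remove squares. Multiply the form by each base element that divides more than half of the coefficients, and remove squares again. The form now has rank at least 18 modulo every odd prime.

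The orthogonal complement of $j$ vectors has rank at least $18-2j$ modulo every odd prime. So patching gives orthogonal vectors $v_1,\dots,v_9$ whose values $f_j$ are pairwise coprime in $R$. If some $f_j$ is zero we are done. Otherwise put $f=\prod f_j$. The discriminant module of $\langle f_1,\dots,f_9\rangle$ has a generator of value $u/f$, with $u$ a unit modulo $f$. Congruences modulo $f$ will refer to its odd part $f_0$.

Call a Gaussian prime $\pi\nmid2f$ *usable* if $i$ or $1+i$ is a non-residue modulo $\pi$. This holds for three quarters of the odd classes modulo a fixed power $2^e$. We seek non-associate usable primes $\pi_1,\dots,\pi_t$, with $t\in\{1,2\}$, such that
$$u\textstyle\prod\pi_j\equiv-1\pmod f .$$
Choose at random $t$, then admissible classes $\xi_j$ modulo $2^ef_0$, then elements of norm at most $X$ in these classes, and test them for primality. Here $\log X$ is a large multiple of $\log\operatorname{N}(2^ef_0)$.

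Apply [TZ, Theorem 1.4] to the ray class field of this modulus. It shows that a random element of the class $\xi$ is prime with probability $\gg1/\log X$, except possibly when $\chi(\xi)=1$ for one exceptional nontrivial quadratic character $\chi=\chi_2\chi_f$. There are three cases.

* If $\chi_2\ne1$, it equals $-1$ on at least a third of the usable classes, so $t=1$ works.
* If $\chi_2=1$ and $\chi_f(-u)=-1$, then $t=1$ works again.
* Otherwise take $t=2$. Then $\chi(\xi_1)=\chi(\xi_2)$, and this value is $-1$ half of the time.

Each trial thus succeeds with probability $\gg(\log X)^{-2}$.

For suitable $\varepsilon_j\in\{1,i,1+i\}$, gluing at $f$ and at the $\pi_j$ gives a self-dual lattice in
$$\langle f_1,\dots,f_9\rangle\perp\langle f\textstyle\prod\pi_j\rangle\perp\langle\varepsilon_1\pi_1,\dots,\varepsilon_t\pi_t\rangle .$$
Lemma 2.1(i) reduces this space to one of finitely many. So we obtain a maximal totally isotropic subspace. Its dimension is at least $(6+t)/2>t+1$, so it meets the span of the $v_j$.

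Repeating this $k$ times gives a totally isotropic subspace of dimension $k$ for a form in $2k+36$ variables. A form over $F$, restricted to vectors over $\mathbb Q(i)$, is a system of at most $\nu$ forms over $\mathbb Q(i)$. We solve them in turn, each on a totally isotropic subspace of the previous ones. ∎

## 3 Computing in 2-towers

Fix $\nu$. A *2-tower* is a chain $F_0\subset F_1\subset\dots\subset F_k$ of quadratic extensions, unramified over $\mathbb Q$ outside $S$, with $i\in F_0$ and $[F_0:\mathbb Q]\le\nu$. Put $d=[F_k:\mathbb Q]$. Every ramification index is a power of 2 times a number at most $\nu$. The usual bound for the different therefore gives
$$\log D_{F_k}\ll d\log(dN_S).\tag{1}$$
In this section *polynomial* means polynomial in $d$, $\log N_S$, $D_{F_0}$ and the length of the input.

For a field $F$ in the tower, let $F(S,2)\subset F^\times/F^{\times2}$ be the group of classes with even valuations outside $S$. We store each class as a small element together with the square root of its ideal. We consider two problems.

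* **Lag$(F)$.** Given a hyperbolic space with a self-dual lattice, find a Lagrangian.
* **Root$(F)$.** Given an ideal $\mathfrak b$ whose class in $\operatorname{Pic}R$ is a square, write $\mathfrak b=\gamma\mathfrak c^2$.

**Theorem 3.1.** *In a 2-tower we can solve $\operatorname{Lag}(F_k)$ and $\operatorname{Root}(F_k)$, find a basis of $F_k(S,2)$, and express given elements in that basis, all in polynomial time.*

Let $F(S,2)^0$ consist of the classes that are squares at every prime above $S$. By class field theory, the Jacobi symbol is a perfect pairing
$$F(S,2)^0\times\operatorname{Pic}(R)/2\longrightarrow\{\pm1\}.\tag{2}$$
To evaluate it, use Lemma 2.2 to replace the ideal by a cyclic one prime to the element. The symbol becomes an ordinary Jacobi symbol. So generators of $F(S,2)$ enable us to do linear algebra in $\operatorname{Pic}(R)/2$.

**Lemma 3.2.** *Theorem 3.1 holds for $k=0$.*

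**Proof.** The class group and units of $F_0$ can be computed in time $D_{F_0}^{O(1)}$ [Len]. Reducing the primes above $S$ and any given ideal by LLL, we obtain $F_0(S,2)$ and solve $\operatorname{Root}(F_0)$.

For $\operatorname{Lag}(F_0)$, alternately apply Lemma 2.1(i) and pass to $v^\perp/v$, with $v$ found by Lemma 2.5. This brings the dimension below $m_\nu$. The space is hyperbolic, so at each odd prime above $S$ we find a self-dual local lattice by diagonalising and solving congruences modulo that prime. We may now apply Lemma 2.1(i) with $S=\{2\}$. By part (ii) there is a Lagrangian among $D_{F_0}^{O(1)}$ small subspaces, and we try them all. ∎

Now let $F/F'$ be a step of the tower, with conjugation $\sigma$, norm $\operatorname{N}$ and trace $\operatorname{Tr}$. We assume that a basis of $F'(S,2)$ is known. The extension $R/R'$ is étale. Hence a hermitian lattice over $R$ and its trace form over $R'$ have the same dual. We write $\operatorname{Tr}\langle\beta\rangle$ for the trace form of the hermitian line $\beta x\,\sigma y$.

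**Lemma 3.3.** *With polynomially many calls to $\operatorname{Lag}(F')$ and $\operatorname{Root}(F')$ we can find generators of $F(S,2)$. After this, an instance of $\operatorname{Root}(F)$ reduces in polynomial time to two instances of $\operatorname{Root}(F')$ and one four-dimensional instance of $\operatorname{Lag}(F')$.*

**Proof.** Suppose $\operatorname{N}\mathfrak b=\gamma\mathfrak c^2$, where $\gamma$ is a local norm above $S$. Then $\gamma$ generates the norm of $\mathfrak b\mathfrak c^{-1}$, so it is a norm by Hasse's theorem. The hermitian plane $\langle1,-\gamma\rangle$ has the self-dual lattice $R\oplus\mathfrak c\mathfrak b^{-1}$. One call to $\operatorname{Lag}(F')$ on its trace form gives $z$ with $\operatorname{N}z=\gamma$. The ideal $z^{-1}\mathfrak b\mathfrak c^{-1}$ has norm 1, so it equals $\mathfrak e/\sigma\mathfrak e$, where $\mathfrak e$ is its numerator. Thus
$$\mathfrak b=z\,\mathfrak e^2\,\mathfrak fR,\qquad \mathfrak f=\mathfrak c/\operatorname{N}\mathfrak e.\tag{3}$$

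Apply this with $\mathfrak b=R$, letting $\gamma$ run over a basis $(u_j)$ of the classes in $F'(S,2)$ that are local norms above $S$. We obtain $R=z_j\mathfrak e_j^2\mathfrak f_jR$ with $\operatorname{N}z_j=u_j$.

Suppose now that $zR\equiv\mathfrak fR$ modulo squares of ideals, for some $z\in F^\times$ and some ideal $\mathfrak f$ of $R'$. Then $\operatorname{N}z\equiv\prod u_j^{x_j}$ modulo squares, for some exponents $x_j$. By Hilbert's Theorem 90 there is $y\in F'^\times$ such that, modulo squares,
$$z\equiv y\prod z_j^{x_j},\qquad \mathfrak f\equiv y\prod\mathfrak f_j^{x_j}.\tag{4}$$
The second congruence follows from the first because $R/R'$ is unramified.

Taking $\mathfrak f=R'$ shows that $F(S,2)$ is generated by $F'(S,2)$ and elements $y_x\prod z_j^{x_j}$. Here $x$ runs over a basis of the relations among the $\mathfrak f_j$ in $\operatorname{Pic}(R')/2$, and $y_x$ is found by $\operatorname{Root}(F')$.

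Finally, let $\mathfrak b$ have square class. One call to $\operatorname{Root}(F')$ gives $\operatorname{N}\mathfrak b=\gamma\mathfrak c^2$. Some multiple of $\gamma$ by $F'(S,2)$ is a norm, so linear algebra with Hilbert symbols makes $\gamma$ a local norm above $S$. We obtain (3). The class of $\mathfrak fR$ is a square, so by (4) some $\mathfrak f\prod\mathfrak f_j^{x_j}$ has square class in $\operatorname{Pic}R'$. We find $x$ by (2), and a second call writes this ideal as $y\mathfrak c_1^2$. Then
$$\mathfrak b=zy\prod z_j^{x_j}\cdot\Big(\mathfrak e\,\mathfrak c_1\prod\mathfrak e_j^{x_j}\Big)^2 .\qquad∎$$

**Lemma 3.4.** *With polynomially many calls to $\operatorname{Root}(F)$ and $\operatorname{Root}(F')$ we can find:*

(i) *ideals $\mathfrak a_j$ generating $\operatorname{Pic}(R)/2$;*

(ii) *a basis of $F(S,2)$, in which given elements can be expressed;*

(iii) *pairs $(\beta,\mathfrak b)$ with $\beta R'=\operatorname{N}\mathfrak b$, such that any element of $F'$ that generates the norm of an ideal is a product of these $\beta$ and the norm of an element.*

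**Proof.** (i) The square roots of the ideals of the generators of $F(S,2)$ generate $\operatorname{Pic}(R)[2]$. Start with this list and repeat the following step. Choose a maximal sublist that is independent in $\operatorname{Pic}(R)/2$. Multiply each other member by members of the sublist to make its class a square, and replace it by a small square root.

The subgroup generated after a step contains every class whose square lay in the subgroup generated before it. So after $\log_2\#\operatorname{Pic}R\ll d+\log D_F$ steps it contains the Sylow 2-subgroup.

(ii) By (2), an element of $F(S,2)$ is determined by its square classes above $S$ and, when these are trivial, by its symbols with the $\mathfrak a_j$.

(iii) Write $\mathfrak a^e=\prod\mathfrak a_j^{e_j}$. Let $e$ run over a basis of the exponent vectors modulo 2 for which $\operatorname{N}\mathfrak a^e$ has square class, and write $\operatorname{N}\mathfrak a^e=\beta\mathfrak c^2$. Take these $\beta$ together with the basis of $F'(S,2)$. They suffice because every ideal of $R$ has the form $z\,\mathfrak c_1^2\mathfrak a^e$. ∎

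**Lemma 3.5.** *Given the data of Lemma 3.4, an $m$-dimensional instance of $\operatorname{Lag}(F)$ reduces in polynomial time to one instance of $\operatorname{Root}(F')$ and two instances of $\operatorname{Lag}(F')$ of dimension at most $3m+4$.*

**Proof.** Let $(V,b,\Lambda)$ be the instance, and write $F=F'(\sqrt a)$.

*Step 1: descending the space.* Put $s(x+y\sqrt a)=y$. The $F'$-form $s\circ b$ is hyperbolic, and the dual of $\Lambda$ for it is $s(R)^{-1}\Lambda$. By Lemma 2.4, one call to $\operatorname{Lag}(F')$ gives a Lagrangian $W$ for $s\circ b$. Thus $b(W,W)\subset F'$.

The $F$-subspace $I=W\cap\sqrt aW$ is totally isotropic, and $I^\perp=W+\sqrt aW$. Replacing $V$ by $I^\perp/I$, we may assume that $V=W\otimes F$. Then $\sigma$ acts on $V$.

*Step 2: the discriminant module.* Let $\Lambda_0=\Lambda\cap W$. By étale descent $R\Lambda_0=\Lambda\cap\sigma\Lambda$. Taking duals gives $R\Lambda_0^\vee=\Lambda+\sigma\Lambda$. So with $J=\Lambda/R\Lambda_0$ we have
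$$(\Lambda_0^\vee/\Lambda_0)\otimes R=J\oplus\sigma J .$$
The formula $\eta(x,y)=b(x,\sigma y)$ defines a nondegenerate $F/R$-valued hermitian form on $J$. The map $x\mapsto x+\sigma x$ is an isometry from $(J,\operatorname{Tr}\eta)$ onto $\Lambda_0^\vee/\Lambda_0$.

The values of $\eta$ generate $\mathfrak f_1^{-1}R/R$ for some ideal $\mathfrak f_1$ of $R'$. By polarisation and patching we find $x_1$ such that $\eta(x_1,x_1)$ is a generator. Then $Rx_1$ splits off orthogonally. Continuing, we get
$$J=Rx_1\perp\dots\perp Rx_w,\qquad Rx_j\cong R/\mathfrak f_jR,\qquad w\le m .$$
Here $\mathfrak f_j$ divides $\mathfrak f_1$, and $\eta(x_j,x_j)$ is represented by some $t_j$ generating $\mathfrak f_j^{-1}/R'$.

*Step 3: moving to a cyclic ideal.* By Lemma 2.2 choose $\alpha_j\in\mathfrak f_j$ with
$$\alpha_jt_j\equiv-1 \bmod \mathfrak f_j,\qquad \alpha_jR'=\mathfrak f_j\mathfrak g_j ,$$
where the $\mathfrak g_j$ are pairwise coprime and $\mathfrak g=\prod\mathfrak g_j$ is cyclic and prime to $\mathfrak f_1$.

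The lattice $R$ in the hermitian line $\langle\alpha_j\rangle$ has discriminant module $\alpha_j^{-1}R/R$, with a generator of value $1/\alpha_j$. Since $1/\alpha_j+t_j$ is integral at the primes dividing $\mathfrak f_j$, the $\mathfrak f_j$-part of this module can be glued to $Rx_j$. We obtain a lattice in
$$W_1=W\perp\operatorname{Tr}\langle\alpha_1\rangle\perp\dots\perp\operatorname{Tr}\langle\alpha_w\rangle$$
whose discriminant module is the trace of a hermitian form on $R/\mathfrak gR$.

*Step 4: completing to a hyperbolic space.* The space $W_1$ becomes hyperbolic over $F$. So its Witt class is a multiple of $\langle1,-a\rangle$ ([Lam], VII.3.2). If its determinant is a square, add $\operatorname{Tr}\langle1\rangle$ to it. Since $I^3=0$, its Witt class is now that of $\operatorname{Tr}\langle\beta_0\rangle$ for some unknown $\beta_0\in F'^\times$.

The Hasse invariants of $W_1$ give the Hilbert symbols $(a,\beta_0)$ above $S$. At an inert prime outside $S$, the trace of a hermitian form on $R/\mathfrak p^e$ is Witt trivial exactly when $e$ is even. Comparing second residues shows that $\beta_0\mathfrak g^{-1}$ has even valuation at these primes. It is therefore the norm of an ideal.

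It follows that some $\mathfrak g\operatorname{N}\mathfrak a^e$ has square class. We find $e$ by (2). One call to $\operatorname{Root}(F')$ then gives $\beta$ and $\mathfrak b$ with
$$\beta R'=\mathfrak g\operatorname{N}\mathfrak b .$$
Multiplying by pairs from Lemma 3.4(iii), we arrange that $\beta$ has the same Hilbert symbols as $\beta_0$ above $S$. Then $\beta/\beta_0$ is a norm, and $W_2=W_1\perp\operatorname{Tr}\langle\beta\rangle$ is hyperbolic.

The lattice $\mathfrak b^{-1}$ in $\langle\beta\rangle$ also has discriminant module $R/\mathfrak gR$. To glue it to the lattice in $W_1$, we must write a given unit of $R'/\mathfrak g=\mathbb Z/M$ as a norm from $R/\mathfrak gR$. Theorem 2.3 does this. So $W_2$ has a known self-dual lattice, and a second call to $\operatorname{Lag}(F')$ gives a Lagrangian of $W_2$.

Over $F$, the trace forms added to $W$ have an explicit Lagrangian $U$. We have $U^\perp/U=V$ in $W_2\otimes F$, so we obtain a Lagrangian of $V$. Finally, $\dim W_2\le3m+4$. ∎

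**Proof of Theorem 3.1.** Whenever we meet an instance of Lag or Root, we first make it small by Lemma 2.1. We then solve it by Lemma 3.2, 3.3 or 3.5. We make the answer small before pulling it back to the original instance.

Consequently every recursive call has input and output of polynomial length, with an exponent independent of its level in the tower. Each instance makes at most three calls at the next level, and the dimension grows by a factor of at most 5. Since $2^k\le d$, both the number of calls and the dimensions are polynomial.

The auxiliary data are computed once for each level, from the bottom up, first by Lemma 3.3 and then by Lemma 3.4. This takes polynomially many further instances. ∎

## 4 Listing points of bounded height

Let $S$ be the set of primes dividing $2\operatorname{disc}(K)\operatorname{N}_{K/\mathbb Q}\Delta$, so that $\log N_S\ll\ell$. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and $\infty$. Put $F_0=K(i,T_0)$. From now on $n$ is a power of 2. We write $\delta_n$ for the Kummer map and $\mathrm{Sel}_n\subset H^1(G_S,E[n])$ for the Selmer group.

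We represent a class in $H^1(G_S,E[n])$ by a cocycle $c$ on $\operatorname{Gal}(F/K)$, where $F$ is the smallest Galois extension containing $i$ and $E[n]$ through which $c$ factors. Then $[F:K]\le n^{O(1)}$, and $\operatorname{Gal}(F/F_0)$ is a 2-group. So $F$ is the top of a 2-tower.

We store $F$ by a reduced integral basis. By (1), the representation has length $(n\ell)^{O(1)}$. Working in composita, we can add and compare classes, and compute $\delta_n(P)$ for a given $P$, in polynomial time.

**Lemma 4.1.** *Let $v$ be a place of $K$ above $S$ or $\infty$. In time $(n\ell)^{O(1)}$ we can decide whether a given class restricts to an element of $\delta_n(E(K_v))$.*

**Proof.** We first find $O(1)$ algebraic points, of bounded degree and height $\ell^{O(1)}$, that generate $E(K_v)/2$. This is the usual local step of a 2-descent, and we explain why it takes polynomial time. The order of the group is known. The class of $(x,y)$ is the square class of $x-\theta$ in the étale algebra $K_v[\theta]/(\theta^3+A\theta+B)$. Infinite places are immediate.

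For finite $v$, divide $\mathbb P^1(K_v)$ into residue discs, and keep subdividing those on which this square class is not constant. There are $O(1)$ such discs at each depth. Beyond depth $O(1+v(\Delta))$, their points have the class of a point of $E(K_v)[2]$.

If the residue field is bounded, as it is for $v\mid2$, we try all the discs. Otherwise we choose subdiscs at random. On those containing no root, the square class is determined by the quadratic characters of at most three distinct irreducible polynomials, of degree at most 3, over the residue field. By Weil's bound, each class that occurs has probability $\gg1$.

The points found also generate $E(K_v)/n$. Adjoin their $n$-division points to $F$ and take the Galois closure, which has degree $n^{O(1)}$. On a decomposition group at $v$, compare $c$ with the $n^{O(1)}$ cocycles that represent $\delta_n(E(K_v))$. ∎

**Proposition 4.2.** *Given $c\in\mathrm{Sel}_n$, its preimages under $\mathrm{Sel}_{2n}\to\mathrm{Sel}_n$ can be listed in time polynomial in $n$, $\ell$, $D$ and $\#\mathrm{Sel}_2$.*

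**Proof.** Enlarge $F$ to contain $E[2n]$, and put $G=\operatorname{Gal}(F/K)$. Choose a cochain $\hat c:G\to E[2n]$ with $2\hat c=c$. A cocycle on $G_S$ lifting $c$ restricts, over $F$, to an element
$$\varphi\in(F(S,2)\otimes E[2])^G .$$
Theorem 3.1 gives a basis of this space.

For any such $\varphi$, construct the extension of degree at most 4 that it defines. Extend $\varphi$ to a cochain $\tilde\varphi$ on $G_S$ using coset representatives. The coboundary $\partial\tilde\varphi$ is a 2-cocycle on $G$. Its class is the transgression of $\varphi$, and is linear in $\varphi$. The lifts of $c$ are the cochains $\hat c+\tilde\varphi+u$, with $u:G\to E[2]$, that satisfy
$$\partial\hat c+\partial\tilde\varphi+\partial u=0 .$$
Linear algebra over $\mathbb F_2$ first finds the admissible $\varphi$, and then the admissible $u$ for any one of them. So we either find that there is no lift, or obtain polynomially many lifts spanning the affine space $Z$ of all lifts. Any affine combination of them is again a lift, so it is defined over an extension of $F$ of degree at most 4.

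For each $v$ above $S$ or $\infty$, the map $Z\to H^1(K_v,E)$ is affine. Its image lies in $H^1(K_v,E)[2]$, because $c$ is a Selmer class. This group has bounded order. So the map can be determined by polynomially many applications of Lemma 4.1.

The Selmer lifts are the solutions of the resulting linear equations. There are at most $4\,\#\mathrm{Sel}_2$ of them, and we remove repeated classes. ∎

Starting from $\mathrm{Sel}_1=0$, we can therefore list $\mathrm{Sel}_n$ in time polynomial in $n$, $\ell$, $D$ and $\#\mathrm{Sel}_n$. Here we use that the orders of $\mathrm{Sel}_2,\mathrm{Sel}_4,\dots$ are nondecreasing. If $\rho=\dim\mathrm{Sel}_2$, the exact sequence $\mathrm{Sel}_2\to\mathrm{Sel}_{2n}\to\mathrm{Sel}_n$ gives $\#\mathrm{Sel}_n\le n^\rho$.

**Theorem 4.3.** *Let $E$ be an elliptic curve over $K$, let $h\ge1$, and let $n\ge2$ be the least power of 2 with $n^2\ge h+\ell$. The points $P\in E(K)$ with $\operatorname{ht}(P)\le h$ can be listed in expected time polynomial in $h$, $\ell$, $D$ and $\#\mathrm{Sel}_n(E/K)$. In particular, the time is $D^{O(1)}(h+\ell)^{O(\rho+1)}$.*

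**Corollary 4.4.** *Let $C$ be a smooth curve over $K$ given by an integral binary quartic, ternary cubic or pair of quaternary quadrics, of length $\ell$ and with factored discriminant. The points of $C(K)$ of height at most $h$ can be listed in time $D^{O(1)}(h+\ell)^{O(\rho+1)}$, where $D$ and $\rho$ refer to the Jacobian.*

**Proof.** The Jacobian and the covering map are given by the classical invariants and covariants [AKM]. The map has degree at most 16, and takes points of height at most $h$ to points of height $O(h+\ell)$. Apply Theorem 4.3 and compute the fibres. ∎

## 5 Proof of Theorem 4.3

We first show how to search a single covering. No equations for it are needed.

Let $c$ be a cocycle as in §4, with field $F$. If $\delta_n(P)$ is the class of $c$, then there is $Q\in E(F)$ with
$$nQ=P,\qquad \sigma Q=Q+c(\sigma)\quad\text{for all }\sigma\in\operatorname{Gal}(F/K).\tag{5}$$
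Let $\mathcal A$ be the lattice of functions $a:E[n]\to\mathcal O_F$ that satisfy $a(\sigma T+c(\sigma))=\sigma a(T)$. It is the ring of integers of an étale $K$-algebra of degree $n^2$, whose factors are subfields of $F$. Give it the Minkowski norm, and put
$$f_a(Q)=\sum_{T\in E[n]}a(T)\,x(Q+T).$$
For $a\neq0$ this is a nonzero rational function on $E$ over $F$, of degree at most $2n^2$.

**Lemma 5.1.** *If $Q$ satisfies (5) with $P\ne O$, and $a\neq0$, then $f_a(Q)\in K$, and its height is at most $\operatorname{ht}(P)+\log\|a\|+O(\ell+\log n)$.*

**Proof.** Galois invariance follows from (5) and the definition of $\mathcal A$. The duplication formula gives $|x(Q)|\le\max(1,|x(2Q)|)$ at finite places, and $|x(Q)|\le\max(10H^{1/6},8|x(2Q)|)$ at infinite places. Iterating $\log_2n$ times bounds every $|x(Q+T)|$ by $\max(1,|x(P)|)$ at finite places, and by $10n^3H^{1/6}\max(1,|x(P)|)$ at infinite places. Now sum over the places. ∎

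**Proposition 5.2.** *Fix $C_0$, and suppose that $n\ge2$ and $n^2\ge\ell$. Given $c$, the points with $\delta_n(P)=c$ and $\operatorname{ht}(P)\le C_0n^2$ can be listed in time $n^{O(1)}$.*

**Proof.** Put $\kappa=[K:\mathbb Q]$ and $M=n^2$. Let $\mathfrak p$ be a prime of $K$ not above $S$, and let $\mathfrak P$ be a prime of $F$ above it. We first find those $P$ for which $x(P)$ is integral at $\mathfrak p$.

Lift each nonzero point of $E(\mathcal O_K/\mathfrak p)$ to a point $P_0\in E(K_{\mathfrak p})$. By Hensel's lemma, solve $nQ_0=P_0$ in $E(F_{\mathfrak P})$ to precision $\mathfrak P^M$. Keep the solutions for which $\sigma Q_0=Q_0+c(\sigma)$ on the decomposition group. The formal group is uniquely $n$-divisible. So the point $Q$ of (5) lies in one of the $O(n^2\operatorname{N}\mathfrak p)$ discs $Q_0+\hat E(\mathfrak p\mathcal O_{K_{\mathfrak p}})$.

Fix a disc, and let $z$ be the parameter of the formal group. No $Q_0+T$ reduces to $O$. Together with Galois invariance, this gives
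$$f_a(Q_0+z)=\sum_{j\ge0}f_j(a)z^j,\qquad f_j(a)\in\mathcal O_{K_{\mathfrak p}} .$$
The conditions $f_j(a)\equiv0 \bmod \mathfrak p^{M-j}$, for $0\le j<M$, define a sublattice of $\mathcal A$ of index at most $(\operatorname{N}\mathfrak p)^{M(M+1)/2}$. Its rank is $\kappa M$. By (1), the root discriminant of $\mathcal A$ has logarithm $O(\ell+\log n)$. Hence LLL finds $a\ne0$ in the sublattice with
$$\kappa\log\|a\|\le\tfrac12(M+1)\log\operatorname{N}\mathfrak p+O(M).$$

If $Q$ lies in the disc, then $\mathfrak p^M$ divides $f_a(Q)$. If also $f_a(Q)\neq0$, then Lemma 5.1 gives
$$M\log\operatorname{N}\mathfrak p\le\tfrac12(M+1)\log\operatorname{N}\mathfrak p+O(M).$$
Since $M\ge4$, this is impossible once $\operatorname{N}\mathfrak p$ exceeds a constant. So $Q$ is a zero of $f_a$. We find the zeros of $f_a$ in $E(F)$ by factoring a polynomial over $F$, multiply them by $n$, and keep those that qualify.

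For $P\ne O$, the denominator of $x(P)$ has $O(n^2)$ prime factors. The set $S$ also has $O(n^2)$ elements. So it suffices to run this procedure for $O(n^2)$ primes $\mathfrak p$, each of norm $n^{O(1)}$. ∎

**Proof of Theorem 4.3.** List $\mathrm{Sel}_n$ by Proposition 4.2, and apply Proposition 5.2 to each class. Every point of $E(K)$ maps to one of these classes. ∎

## 6 Computing Mordell–Weil groups

Let $r$ be the rank of $E(K)$, and let $\lambda_1\le\dots\le\lambda_r$ be the successive minima of $\hat h$. Put
$$\Theta=\prod_{i=1}^r\max(\ell,\lambda_i).$$
Every generating set contains a point of canonical height at least $\lambda_r$. So, for bounded $r$, the quantity $\Theta$ is polynomial in the lengths of the input and of any correct output.

**Theorem 6.1.** *There is an algorithm which, whenever $\mathrm{Sha}(E/K)[2^\infty]$ is finite, returns the rank and generators of $E(K)$. Its expected running time is polynomial in $\ell$, $D$, $r!$, $\Theta$ and $\#\mathrm{Sha}(E/K)[2^\infty]$.*

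**Corollary 6.2.** (i) *The running time is polynomial in $H$, $r!$, $\max(1,\operatorname{Reg}E)$ and $\#\mathrm{Sha}[2^\infty]$. For this bound the factorisation of $\Delta$ need not be given.*

(ii) *If $K=\mathbb Q$ and the full Birch and Swinnerton-Dyer conjecture holds for $E$, the running time is $(r!\,H)^{O(1)}$. If $L(E,s)$ also satisfies the Riemann hypothesis, it is $H^{O(1)}$.*

Write $|P|=\hat h(P)^{1/2}$ and $\mu_i=\max(\ell,\lambda_i)^{1/2}$. Torsion is bounded by Merel's theorem. By Masser's theorem [Mas], every non-torsion point has $\hat h(P)\gg\ell^{-3}$. So $j$ independent points have Gram determinant at least $(Cj\ell^3)^{-j}$ for a constant $C$. Repeated doubling computes $\hat h(P)$ to within $\epsilon$ in time polynomial in $\ell$, $\operatorname{ht}(P)$ and $1/\epsilon$. This allows us to test the points below for independence within the stated time.

Call a free subgroup $\Gamma\subset E(K)$ *2-saturated* if $\Gamma/2\Gamma$ injects into $E(K)/(2E(K)+E(K)_{\rm tors})$. Then $\Gamma\cap nE(K)=n\Gamma$ for every power $n$ of 2.

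**Lemma 6.3.** *Let $\Gamma$ be 2-saturated, with basis $P_1',\dots,P_j'$ and given bounds $b_i\ge\max(1,|P_i'|)$. Let $n\ge2$ and $n^2\ge\ell$. We can list $\mathrm{Sel}_n/\delta_n\Gamma$, and find a set of points of norm $O(n)$ that meets every coset $P+\Gamma$ with $|P|\le n$. The time is polynomial in $n$, $\ell$, $D$, $r!$, $\prod b_i$, $n^{r-j}$ and $\#\mathrm{Sha}[n]$.*

**Proof.** Let $m<n$ be a power of 2, and suppose that we have representatives of $\mathrm{Sel}_m/\delta_m\Gamma$. Every class of $\mathrm{Sel}_{2m}$ is, modulo $\delta_{2m}\Gamma$, a lift of one of them. Since $\Gamma$ is 2-saturated, two such lifts are equivalent exactly when they differ by one of the $2^j$ elements of $\delta_{2m}(m\Gamma)$. So Proposition 4.2 gives representatives at level $2m$. Each of these lists has $O(n^{r-j}\#\mathrm{Sha}[n])$ elements.

Let $X$ be the set of sums $\sum a_iP_i'$, where $0\le a_i<n$ and $a_i$ is a multiple of $\lceil n/(jb_i)\rceil$. Then $\#X\le\prod(jb_i+1)$. Every element of $\Gamma$ is congruent modulo $n\Gamma$ to some $x+\gamma$ with $x\in X$, $\gamma\in\Gamma$ and $|\gamma|\le n$.

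Apply Proposition 5.2 to $c+\delta_n(x)$, for every representative $c$ and every $x\in X$. If $|P|\le n$, then $\delta_n(P)=c+\delta_n(x+\gamma)$ for some such $c$, $x$ and $\gamma$. The point $P-\gamma$ has norm at most $2n$, so it is found. ∎

**Proof of Theorem 6.1.** We work in stages $n=n_0,2n_0,4n_0,\dots$, where $n_0\ge2$ is the least power of 2 with $n_0^2\ge\ell$. We keep a list $P_1,\dots,P_j$ of independent points, which is initially empty.

At each stage we first 2-saturate the group that they generate. This is done by repeatedly testing sums of subsets of a basis, plus torsion points, for divisibility by 2. The result $\Gamma$ has a basis that is triangular in the $P_i$ modulo torsion, with coefficients of absolute value at most 1. We may therefore take $b_i\ll1+\sum_{l\le i}|P_l|$.

We then apply Lemma 6.3, and extend the list by as many independent points as possible from among those found. After stage $n$, the rational span of the list contains every point of norm at most $n$.

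It follows that at the start of any stage $n\le2\mu_i$ for all $i$ with $j<i\le r$. Hence $n^{r-j}\le2^r\Theta^{1/2}$. It also follows that the point added in position $i$ has norm $O(\mu_i)$. Thus $\prod b_i\le(Cr)^r\Theta^{1/2}$ for a constant $C$. So each stage takes time polynomial in $n$ and the quantities in the theorem.

We stop at the first stage at which
$$\#(\mathrm{Sel}_n/\delta_n\Gamma)<n\qquad\text{and}\qquad\sum b_i\le n .$$
If $j<r$, the group on the left contains $E(K)/(\Gamma+nE(K))$, whose order is at least $n$. So the first condition proves that $j=r$. The second then shows that every coset of $\Gamma$ in $E(K)$ contains a point of norm at most $n$. Hence $\Gamma$ and the points found generate $E(K)$.

Finally, $j=r$ after the first stage with $n\ge\mu_r$. From then on the quotient has order $O(\#\mathrm{Sha}[2^\infty])$. So we stop when $n$ is still of polynomial size. ∎

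**Proof of Corollary 6.2.** (i) We have $D\le H^{O(1)}$, and $\Delta$ can be factored by trial division. Masser's bound and Minkowski's second theorem give $\Theta\le(Cr\ell^4)^r\operatorname{Reg}E$. Also $\ell^r\le r!\,e^\ell=r!\,H$.

(ii) The convexity bound and Cauchy's formula give $|L^{(r)}(E,1)|/r!\le H^{O(1)}$, and the real period is at least $H^{-O(1)}$. The conjectural formula therefore gives $\operatorname{Reg}E\cdot\#\mathrm{Sha}\le H^{O(1)}$, as in [Man]. The regulator is at least $(Cr\ell^3)^{-r}$, so both factors are at most $(r!\,H)^{O(1)}$. Under the Riemann hypothesis $r\ll\ell/\log(2\ell)$ by [Me], and hence $r!\le H^{O(1)}$. ∎

**Example 6.4.** Let $p$ be a prime and $E:y^2=x^3-p^2x$. Here $D=1$, the discriminant is already factored, and $\rho\le6$. Run Theorem 4.3 with $h=2,4,8,\dots$ until a non-torsion point appears. If $p$ is a congruent number, this finds a rational right triangle of area $p$. The expected time is polynomial in $\log p$ and the number of digits of the smallest such triangle, and no conjecture is needed.
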